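\documentclass[10pt]{article}
\usepackage[a4paper, total={6.5in, 10in}]{geometry}
\usepackage[parfill]{parskip}
\usepackage[leqno]{amsmath}
\usepackage{amssymb,amsthm,mathrsfs}
\usepackage[shortlabels]{enumitem}
\usepackage{titlesec}
\usepackage{hyperref}

\newtheorem{keytheorem}{Theorem}
\renewcommand{\thekeytheorem}{\Alph{keytheorem}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{notation}[theorem]{Notation}

\titleformat{\section}{\normalfont\bfseries\large\centering}{\S\,\thesection}{0.5em}{}
\titleformat{\subsection}[runin]{\normalfont\bfseries}{\S\,\thesubsection}{0.5em}{}[.]

\newcommand{\bbC}{\mathbb{C}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\bbP}{\mathbb{P}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\OO}{\mathscr{O}}
\newcommand{\HH}{\mathrm{H}}
\newcommand{\SL}{\mathrm{SL}}
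\newcommand{\Db}{\mathbf{D}^{\mathrm{b}}}
\newcommand{\Dm}{\mathbf{D}^{\mathbf{0}}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{\mathbf{R}Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Tot}{Tot}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\ch}{ch}

\begin{document}
\title{\huge Spherical complexes on a flopped projective space}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
    We classify spherical objects on the standard flop in every dimension, and
    more generally on every Calabi--Yau sum of negative line bundles over
    \(\bbP^n\). Each is obtained from the structure sheaf of the zero section
    using shifts, line bundles, and the twist in that sheaf. The same holds for
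    \(\bbP\)-objects on the Mukai flop.

    This determines the relative autoequivalence groups. For standard and Mukai
    flops the group is, modulo shifts, the free fundamental group of the
    stringy K\"ahler moduli space. We also compute, up to index two, the
    autoequivalence group of a projective variety whose (anti)canonical model is
    given by such a contraction.
\end{abstract}

\medskip

A flop comes with a supply of derived equivalences, and one would like to know
whether there are any others. When the flopping locus is a curve this has been
answered by classifying the objects in which one can twist. Ishii--Uehara
\cite{IU} do so for type A surfaces, Keating--Smith \cite{KS} for the Atiyah
flop, Hara--Wemyss \cite{HW} for null categories of 3-fold flops, and Shimpi
\cite{Shi} for an arbitrary irreducible flopping curve.

The basic flops in higher dimensions replace the curve with a projective space.
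Their derived equivalences go back to Bondal--Orlov, Kawamata, and Namikawa
\cite{BO,Kaw,Nam}, and the autoequivalences obtained by flopping back and forth
are well understood \cite{ADM,Har,Bar}. As far as we know, it has not been
decided for any standard or Mukai flop of \(\bbP^n\) with \(n\geq 2\) whether
these exhaust the possibilities. The methods used for curves do not carry over:
every stable bundle on \(\bbP^n\) now gives a brick, so a list of all bricks or
all hearts is out of reach.

We show that the spherical objects can nonetheless be listed, in all dimensions
at once.

\subsection*{Spheres, classified} Fix \(n\geq 1\) and positive integers
\(d_1,\dots,d_m\) with sum \(n+1\), and consider the Calabi--Yau variety
\[
    W=\Tot\big(\OO_{\bbP^n}(-d_1)\oplus\dots\oplus\OO_{\bbP^n}(-d_m)\big)
    \longrightarrow \Spec R,\qquad R=\Gamma(W,\OO_W),
\]
with zero section \(P\). The case \(d_1=\dots=d_{n+1}=1\) is the \emph{standard
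flop}, and the case \(m=1\) is the canonical bundle of \(\bbP^n\). An object
\(E\in\Db W\) supported on \(P\) is \emph{spherical} if
\(\Ext^*(E,E)\cong\bbC\oplus\bbC[-\dim W]\), and it then induces a twist
autoequivalence \(T_E\) \cite{ST}. The sheaf \(\OO_P\) is an example.

\begin{keytheorem}[= \ref{cor:spheres}, \ref{cor:W}]\label{key:spheres}
    Every spherical object of \(\Db W\) supported on \(P\) is obtained from
    \(\OO_P\) by iterated applications of the functors \([1]\),
    \((-)\otimes\OO(1)\), \(T_{\OO_P}\) and their inverses.
\end{keytheorem}

For \(n=1\) this recovers the results of \cite{IU} on the \(\mathrm{A}_1\)
surface and of \cite{KS} on the conifold.

\subsection*{Monodromy accounts for everything} The stringy K\"ahler moduli
space of \(W\) is a sphere with three punctures if \(m\geq 2\). If \(m=1\), one
puncture is replaced by an orbifold point of order \(n+1\). Its fundamental
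group acts on \(\Db W\), with \((-)\otimes\OO(1)\) and \(T_{\OO_P}\) as
monodromies \cite{HLS}. For flopping curves, the expectation that such an action
is faithful and yields all \(R\)-linear autoequivalences up to shift is recorded
at the end of the introduction to \cite{Shi}. We prove the corresponding
statement here.

\begin{keytheorem}[= \ref{cor:aut}, \ref{cor:W}]\label{key:aut}
    The group \(\Aut_R(W)\) of \(R\)-linear Fourier--Mukai autoequivalences of
    \(\Db W\) is generated by \([1]\), \((-)\otimes\OO(1)\) and \(T_{\OO_P}\).
    It is isomorphic to \(\bbZ\times(\bbZ\ast\bbZ)\) if \(m\geq 2\), and to
    \(\bbZ\times\big(\bbZ\ast\bbZ/(n+1)\big)\) if \(m=1\).
\end{keytheorem}

For the canonical bundle of \(\bbP^2\) the free product is \(\Gamma_1(3)\),
which Bayer--Macr\`i \cite{BM} found among the autoequivalences preserving a
component of the stability manifold. Freeness of groups generated by two twists
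is known in considerable generality \cite{Kea,HK}, so the main content of
Theorem~\ref{key:aut} is the generation statement.

\subsection*{Mukai flops} On \(T^*\bbP^n\) the role of spheres is played by
\emph{\(\bbP^n\)-objects}, whose self-extension algebra is
\(\HH^*(\bbP^n,\bbC)\). These induce the \(\bbP\)-twists of Huybrechts--Thomas
\cite{HT}.

\begin{keytheorem}[= \ref{cor:mukai}]\label{key:mukai}
    Let \(n\geq 2\). Shifts, line bundles, and the \(\bbP\)-twist in the
    structure sheaf of the zero section generate all Fourier--Mukai
    autoequivalences of \(\Db(T^*\bbP^n)\) that are linear over its ring of
    functions. The group they generate is \(\bbZ\times(\bbZ\ast\bbZ)\), and it
    acts transitively on the \(\bbP^n\)-objects supported on the zero section.
\end{keytheorem}

\subsection*{Projective varieties} Bondal--Orlov \cite[proposition 4.17]{Huy}
show that a smooth projective variety with ample canonical or anticanonical
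bundle has only \emph{standard} autoequivalences, composed of shifts, line
bundles, and automorphisms. The local results tell us what happens when
ampleness fails along a flopping \(\bbP^n\).

\begin{keytheorem}[= \ref{cor:projective}]\label{key:projective}
    Let \(\pi:\mathcal{V}\to\overline{\mathcal{V}}\) be a birational morphism of
    projective varieties, with \(\mathcal{V}\) smooth, which contracts
    \(P\cong\bbP^n\) \((n\geq 2)\) to a point and is an isomorphism elsewhere.
    Suppose the formal neighbourhood of \(P\) is that of a standard or Mukai
    flop, and that a non-zero power of \(\omega_{\mathcal{V}}\) is the pullback
    of an ample line bundle. Then the spherical \textup{(}resp.\
    \(\bbP\)-\textup{)}twists in the sheaves \(\OO_P(k)\), \(k\in\bbZ\), freely
    generate a group \(F\), and \(F\rtimes\Aut^{\mathrm{st}}(\mathcal{V})\) is a
    subgroup of index at most two in \(\Aut(\Db\mathcal{V})\).
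\end{keytheorem}

\subsection*{Height in place of spread} As in \cite{IU,HW,Shi}, we simplify a
complex by twisting away an extreme piece of it. The difference lies in how
``extreme'' is measured. Rigid objects are equivariant for simply connected
semisimple groups, a principle we take from Polishchuk \cite{Pol} and Seidel
\cite{Sei}. We apply it to a copy of \(\SL_2\) that fixes the exceptional locus
of the flop of \(W\) pointwise, and filter a complex by weights rather than by
cohomological degree.

The Weyl group identifies the highest and lowest pieces of this filtration. A
vanishing of extensions between the two ends therefore becomes a condition on a
single object, and it forces that object to be a sum of shifts of one line
bundle (Lemma~\ref{lem:top}). A second vanishing shows that a twist in this line
bundle shrinks the highest piece (Theorem~\ref{thm:descent}).

The method does not classify tilting complexes or t-structures, and we make no
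claim about connectedness of the stability manifold. Those parts of \cite{Shi}
are not generalised here.

\section{The anatomy of equivariant complexes}\label{sec:anatomy}

We work over \(\bbC\), and write \(r=n+1=\sum d_i\) and \(D=r+m-1=\dim W\), so
that \(D\geq 2\). Grade \(\bbC[x_1,\dots,x_r,y_1,\dots,y_m]\) by \(\deg x_i=-1\)
and \(\deg y_i=d_i\). The degree zero part is \(R\), and \(W=\{x\neq 0\}/\Gm\).
It is more convenient to work on the other quotient
\[
    X=[\{y\neq 0\}/\Gm]=\Tot\big(V\otimes\OO_B(-1)\big),\qquad
    B=\bbP(d_1,\dots,d_m),\quad V=\bbC^r.
\]
This is a smooth Deligne--Mumford stack with trivial canonical bundle, and the
map \(X\to\Spec R\) is an isomorphism away from the zero section \(i:B\to X\).
For the standard flop, \(X\) and \(W\) are isomorphic varieties with the roles
of \(x\) and \(y\) exchanged. We use two well-known facts.
\begin{itemize}
    \item The weighted projective stack \(B\) has \(\omega_B=\OO(-r)\), and
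        \(\OO(k+1),\dots,\OO(k+r)\) is a full exceptional collection for each
        \(k\) \cite{AKO}. The group \(\Pic B\) is generated by \(\OO(1)\). It
        is \(\bbZ\) if \(m\geq 2\), and \(\bbZ/r\) if \(m=1\) (when \(B\) is the
        classifying stack of \(\mu_r\)). For \(t\geq 0\), the cohomology of
        \(\OO(t)\) is \(\bbC[y]_t\) in degree zero.
    \item The bundle \(\mathscr{T}=\OO\oplus\dots\oplus\OO(r-1)\) on \(X\) and
        the corresponding bundle on \(W\) are tilting, with the same
        endomorphism \(R\)-algebra \(\Lambda\) \cite[\S 8]{VdB}. This gives an
        \(R\)-linear equivalence \(\Omega:\Db X\to\Db W\).
\end{itemize}
Write \(\Dm X\subset\Db X\) for the full subcategory of complexes supported on
\(B\), and \(S_k=i_*\OO_B(k)\) for \(k\in\Pic B\). The Koszul resolution gives
\begin{equation}\label{eqn:ext}
    \Ext^*_X(S_k,S_l)=\bigoplus_{j=0}^r
    \HH^*\big(B,\OO(l-k-j)\big)\otimes{\textstyle\bigwedge^j}V\,[-j],
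\end{equation}
so each \(S_k\) is spherical. Its twist \(T_k\) satisfies \(T_kS_k=S_k[1-D]\),
and there are exact triangles
\[
    \RHom(S_k,E)\otimes S_k\to E\to T_kE,\qquad
    T_k^{-1}E\to E\to\RHom(E,S_k)^*\otimes S_k.
\]
Let \(F\) be the group generated by the \(T_k\), and let \(L=(-)\otimes\OO(1)\).
Thus \(LT_kL^{-1}=T_{k+1}\).

The group \(\SL(V)\) acts on \(X\) and fixes \(B\) pointwise. For the standard
flop a second group \(\SL(V')\cong\SL_r\) acts on the coordinates \(y_i\), and
we set \(G=\SL(V)\times\SL(V')\). In all other cases we set \(G=\SL(V)\). Both
\(\Omega\) and the twists \(T_k\) lift to \(G\)-equivariant complexes. The next
lemma is a variant of results in \cite{Pol,Sei}.

\begin{lemma}\label{lem:linearise}
    Every spherical object \(E\in\Dm X\) has a unique \(G\)-equivariant
    structure.

    \begin{proof}
        Let \(a,\mathrm{pr}:G\times X\to X\) be the action and the projection.
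        Push \(\mathbf{R}\mathcal{H}om(a^*E,\mathrm{pr}^*E)\) forward to \(G\)
        to get a perfect complex \(\mathcal{H}\), whose fibre at \(g\) is
        \(\RHom(g^*E,E)\). The fibre at \(1\) has no cohomology in negative
        degrees or in degree \(1\). So \(\mathrm{id}_E\) extends to a local
        section of \(\HH^0(\mathcal{H})\), and \(g^*E\cong E\) for all \(g\)
        near \(1\). Such elements generate \(G\), so this holds for all \(g\).

        Hence \(\HH^0(\mathcal{H})\) is a line bundle, and it is trivial since
        \(\Pic G=0\). Invertible functions on \(G\) and on \(G\times G\) are
        constant. Thus there is a unique isomorphism
        \(a^*E\to\mathrm{pr}^*E\) restricting to the identity at \(1\), and it
        satisfies the cocycle condition. As \(E\) has no negative
        self-extensions, this descent datum is effective
        \cite[th\'eor\`eme 3.2.4]{BBD}.
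    \end{proof}
\end{lemma}

In particular the extensions between any two spherical objects form a
representation of \(G\), and this representation is unchanged when both objects
are moved by an element of \(F\) or by \(\Omega\).

\subsection{Layers} Write \(u=x_1\) and \(v=x_2\), which are sections of
\(\OO_X(-1)\), and let \(\SL_2\subset\SL(V)\) be the subgroup acting on these two
coordinates. \emph{Weights} will always refer to the diagonal torus of this
\(\SL_2\), normalised so that \(u\) has weight \(1\) and \(v\) has weight
\(-1\). The fixed locus
\[
    Y=\{u=v=0\}=\Tot\big(\OO_B(-1)^{\oplus r-2}\big)
\]
has dimension \(D-2\) and canonical bundle \(\OO(-2)\), and the projection
\(p:X\to Y\) is a vector bundle of rank two. We regard the \(S_k\) as sheaves on
\(Y\) too.

\begin{notation}
    If \(E\in\Dm X\) is \(\SL_2\)-equivariant, then \(p_*E\) is a finite direct
    sum \(\bigoplus_{a\in\bbZ}E_a\) of weight components \(E_a\in\Dm Y\). We
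    call these the \emph{layers} of \(E\). The \emph{height} of \(E\neq 0\) is
    the largest \(h\) with \(E_h\neq 0\), and \(E_h\) is the \emph{top layer}.
\end{notation}

Multiplication by the coordinates gives maps \(u:E_a\to E_{a+1}(-1)\) and
\(v:E_a\to E_{a-1}(-1)\). The Weyl element of \(\SL_2\) gives isomorphisms
\(E_a\cong E_{-a}\) that exchange \(u\) and \(v\) up to sign. In particular
heights are non-negative.

Every sheaf \(E\) on \(X\) has a functorial Koszul resolution of length two by
twists of \(p^*p_*E\). For equivariant complexes \(E,E'\in\Dm X\), it yields a
spectral sequence converging to the weight \(w\) part \(\Ext^*_X(E,E')_w\),
whose first page consists of three columns
\begin{equation}\label{eqn:ss}\tag{\(\ast\)}
    \bigoplus_a\Ext^*_Y(E_a,E'_{a+w})\longrightarrow
    \bigoplus_{a,\pm}\Ext^*_Y\big(E_a,E'_{a+w\pm1}(-1)\big)\longrightarrow
    \bigoplus_a\Ext^*_Y\big(E_a,E'_{a+w}(-2)\big).
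\end{equation}
The maps are \(\varphi\mapsto([u,\varphi],[v,\varphi])\) and
\((\psi_+,\psi_-)\mapsto[u,\psi_-]-[v,\psi_+]\). The columns contribute with
degree shifts \(0,1,2\), and the edge map to the first column is induced by
\(p_*\). The only other differential runs from the first column to the third, so
the middle cohomology of \eqref{eqn:ss} always survives.

If \(E\) and \(E'\) have heights \(h\) and \(h'\), then no weight greater than
\(h+h'+1\) occurs, and
\begin{equation}\label{eqn:topweight}
    \Ext^*_X(E,E')_{h+h'+1}=\Ext^*_Y\big(E_{-h},E'_{h'}(-1)\big)[-1].
\end{equation}

\begin{lemma}\label{lem:delta}
    We have \(\Ext_Y^*(S_0,S_0)=\bbC\) and \(\Ext^*_Y(S_0,S_0(-2))=\bbC[2-D]\).
    The dimension \(\delta(t)\) of \(\Ext^*_Y(S_0,S_t(-1))\) satisfies
    \(\delta(0)=0\), \(\delta(\pm1)=1\), and \(\delta(t)\geq 2\) for all other
    \(t\in\Pic B\).

    \begin{proof}
        As in \eqref{eqn:ext}, we have
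        \(\Ext^*_Y(S_0,S_t(-1))=\bigoplus_{j=0}^{r-2}
        \HH^*(\OO_B(t-1-j))\otimes\bigwedge^j\bbC^{r-2}[-j]\). This settles the
        cases \(t=0,\pm1\). Serre duality gives \(\delta(t)=\delta(-t)\), so we
        may take \(t\geq 2\).

        If \(t\leq r-2\), then the summand \(j=t-1\) has dimension
        \(\binom{r-2}{t-1}\geq 2\). This covers all remaining classes when
        \(m=1\). Suppose then that \(m\geq 2\) and \(t\geq r-1\), so that the
        twists \(t-1-j\) run over \(r-1\) consecutive non-negative integers. If
        these are positive, they include a multiple of \(d_1\) and a multiple of
        \(d_2\). Otherwise \(r\geq 3\), and they include \(0\) and
        \(\min(d_1,d_2)\). In either case two distinct monomials contribute.
    \end{proof}
\end{lemma}

By \eqref{eqn:topweight} and Weyl symmetry, the highest possible weight of
\(\Ext^*(E,E)\) is governed by extensions from the top layer to a twist of
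itself. These rarely vanish.

\begin{lemma}\label{lem:top}
    If \(0\neq M\in\Dm Y\) satisfies \(\Ext_Y^*(M,M(-1))=0\), then
    \(M\cong U\otimes S_k\) for some \(k\in\Pic B\) and some graded vector space
    \(U\).

    \begin{proof}
        The coordinates \(x_3,\dots,x_r\) give maps \(M\to M(-1)\), which must
        be zero. Tensoring with their Koszul complexes one at a time shows that
        \(M\) is a direct summand of \(\iota_*\mathbf{L}\iota^*M\), where
        \(\iota:B\to Y\) is the zero section. Pushing forward along \(Y\to B\)
        is conservative and left inverse to \(\iota_*\), so \(\iota_*\)
        preserves indecomposability. By the Krull--Schmidt theorem,
        \(M\cong\iota_*M'\) for some \(M'\in\Db B\).

        Set \(\mathscr{E}=M'^{\vee}\otimes^{\mathbf{L}}M'\). The hypothesis now
        reads
        \[
            \bigoplus_{j=0}^{r-2}\HH^*\big(B,\mathscr{E}(-1-j)\big)\otimes
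            {\textstyle\bigwedge^j}\bbC^{r-2}[-j]=0.
        \]
        Thus \(\mathscr{E}\) is right orthogonal to \(\OO(1),\dots,\OO(r-1)\),
        and so is a direct sum of shifts of \(\OO_B\). Restriction to a point
        \(b:\Spec\bbC\to B\) is therefore an isomorphism of graded algebras
        \(\Ext^*(M',M')\to\End^*(\mathbf{L}b^*M')\). Lifting idempotents, we can
        write \(M'\) as a direct sum of objects \(M'_\alpha\) whose fibres at
        \(b\) are one-dimensional. Each
        \(M_\alpha'^\vee\otimes^{\mathbf{L}}M'_\beta\) is a summand of
        \(\mathscr{E}\), hence a single shift of \(\OO_B\). It follows that the
        \(M'_\alpha\) are all shifts of one line bundle.
    \end{proof}
\end{lemma}

\subsection{Going down} The next weight decides which way to twist.

\begin{theorem}\label{thm:descent}
    Let \(0\neq E\in\Dm X\) be an \(\SL_2\)-equivariant complex such that
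    \(\Ext^*(E,E)\) has weights in \(\{-1,0,1\}\). Then there is a \(g\in F\)
    such that \(gE\) has height zero.

    \begin{proof}
        Suppose \(E\) has height \(h\geq 1\), so that \(\Ext^*(E,E)\) vanishes
        in weights \(2h+1\) and \(2h\). Write \(M=E_h\) and \(N=E_{h-1}\). By
        \eqref{eqn:topweight} and Lemma~\ref{lem:top} we have
        \(M\cong U\otimes S_k\). After tensoring with a line bundle we may take
        \(k=0\), and we write \(S=S_0\) and \(T=T_0\).

        We show that one of \(TE\) and \(T^{-1}E\) has height at most \(h\),
        with weight \(h\) layer \(U'\otimes S\) for some \(U'\) of smaller total
        dimension than \(U\). The hypothesis is preserved by twists, so the
        theorem follows by induction on \((h,\dim U)\).

        Set \(K=\Ext^*_Y(S,N(-1))\). By Lemma~\ref{lem:delta}, composing with
        \(v:M\to N(-1)\) and \(u:N\to M(-1)\) gives linear maps
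        \[
            U\xrightarrow{\ \bar v\ }K\xrightarrow{\ \bar u\ }U[2-D].
        \]
        Write \(s=\dim U\), \(\kappa=\dim K\), \(\alpha=\rk\bar v\) and
        \(\beta=\rk\bar u\). Serre duality on \(Y\) identifies
        \(\Ext^*_Y(N,S(-1))\) with a shift of \(K^*\). Under this
        identification, precomposition with \(u\) and \(v\) gives the transposed
        maps
        \[
            U^*=\Ext^*_Y(M,S)\xrightarrow{\ \bar u^*\ }\Ext^*_Y(N,S(-1))
            \xrightarrow{\ \bar v^*\ }\Ext_Y^*(M,S(-2))=U^*[2-D].
        \]

        \emph{Step 1: we have \(2\max(\alpha,\beta)>\kappa\).} Consider
        \eqref{eqn:ss} for \(\Ext^*(E,E)_{2h}\). Use the Weyl element to
        identify \(E_{-h}\) with \(M\) and \(E_{1-h}\) with \(N\). Up to signs
        the first page becomes
        \[
            \Ext^*_Y(M,M)\xrightarrow{\varphi\mapsto(v\varphi,\,\varphi u)}
            \Ext^*_Y(M,N(-1))\oplus\Ext^*_Y(N,M(-1))
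            \xrightarrow{(\psi,\chi)\mapsto u\psi+\chi v}\Ext^*_Y(M,M(-2)).
        \]
        Ignoring degrees, this is
        \(U^*\otimes U\to(U^*\otimes K)\oplus(K^*\otimes U)\to U^*\otimes U\).
        The first map has kernel \(\ker\bar u^*\otimes\ker\bar v\), and the
        second has image
        \(U^*\otimes\operatorname{im}\bar u+\operatorname{im}\bar v^*\otimes U\).
        Both therefore have rank \(s^2-(s-\alpha)(s-\beta)\). The middle
        cohomology survives to \(\Ext^*(E,E)_{2h}=0\), so the middle term has
        dimension \(2s\kappa=2\big(s^2-(s-\alpha)(s-\beta)\big)\). That is,
        \[
            \kappa=\alpha+\beta-\alpha\beta/s.
        \]
        This gives the inequality unless \(\alpha=\beta=0\). In that case the
        second differential would have to be an isomorphism from the first
        column to the third. But it is a map \(U^*\otimes U\to U^*\otimes U\) of
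        degree \(1-D\neq 0\), and \(U\) is non-zero and finite-dimensional, so
        this is impossible.

        \emph{Step 2: the top layers of the twists.} By \eqref{eqn:topweight}
        and the vanishing \(\delta(0)=0\), the weights of \(\Ext^*(S,E)\) are at
        most \(h\). So \(TE\) has height at most \(h\). Its weight \(h\) layer
        is the cone of \(\varepsilon\otimes\mathrm{id}_S\), where
        \[
            \varepsilon:H=\Ext^*_X(S,E)_h\longrightarrow\Ext^*_Y(S,M)=U
        \]
        is the edge map. This cone is \(U'\otimes S\) with
        \(\dim U'=s+\dim H-2\rk\varepsilon\).

        The first page of \eqref{eqn:ss} for \(H\) is
        \(U\xrightarrow{\bar v}K\xrightarrow{\bar u}U[2-D]\). If the second
        differential has rank \(\rho\), then
        \[
            \rk\varepsilon=s-\alpha-\rho,\qquad
            \dim H=(s-\alpha-\rho)+(\kappa-\alpha-\beta)+(s-\beta-\rho).
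        \]
        Hence \(\dim U'=s+\kappa-2\beta\).

        Likewise the weights of \(\Ext^*(E,S)\) are at least \(-h\), so
        \(T^{-1}E\) has height at most \(h\). Its weight \(h\) layer is computed
        in the same way from the edge map \(\Ext^*_X(E,S)_{-h}\to U^*\). The
        first page now has differentials \(\bar u^*\) and \(\bar v^*\), in this
        order, so the roles of \(\alpha\) and \(\beta\) are exchanged. The layer
        is thus \(U''\otimes S\) with \(\dim U''=s+\kappa-2\alpha\).

        By step 1, one of \(\dim U'\) and \(\dim U''\) is less than \(s\).
    \end{proof}
\end{theorem}

\subsection{Going up} Twisting in any other line bundle increases the height.

\begin{lemma}\label{lem:growth}
    Suppose \(E\) has height \(h\) and top layer \(U\otimes S_l\). If
    \(k\neq l\) and \(j\neq 0\), then \(T_k^jE\) has height \(h+1\) and its top
    layer is a sum of shifts of \(S_k\).

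    \begin{proof}
        By \eqref{eqn:topweight} and Lemma~\ref{lem:delta}, the highest weight
        of \(\Ext^*(S_k,E)\) is \(h+1\). Let \(H\neq 0\) be this weight space.
        Since \(\RHom(S_k,T_k^jE)=\RHom(S_k,E)[j(1-D)]\), each \(T^j_kE\) has
        height at most \(h+1\). Its weight \(h+1\) layer is \(U_j\otimes S_k\),
        where \(U_0=0\) and there are exact triangles of graded vector spaces
        \[
            H[j(1-D)]\longrightarrow U_j\longrightarrow U_{j+1}.
        \]
        Let \(q_-\) and \(q_+\) be the lowest and highest degrees of \(H\). As
        \(D>1\), induction shows that for \(j\geq 1\) the highest degree of
        \(U_j\) is exactly \(q_++(j-1)(D-1)-1\), and the lowest degree of
        \(U_{-j}\) is exactly \(q_--j(D-1)\). In particular these spaces are
        non-zero.
    \end{proof}
\end{lemma}

\begin{corollary}\label{cor:spheres}
    The twists \(T_k\) \((k\in\Pic B)\) freely generate \(F\). Every spherical
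    object of \(\Dm X\) has the form
    \[
        T_{k_h}^{j_h}\cdots T_{k_1}^{j_1}\,S_{k_0}[b],\qquad
        k_a\neq k_{a-1},\quad j_a\neq 0,
    \]
    where \(h\) is its height. Moreover, if \(k\neq l\) and \(g\in F\) sends both
    \(S_k\) and \(S_l\) to objects of height zero, then \(g=1\).

    \begin{proof}
        By Lemma~\ref{lem:growth} the displayed object has height \(h\). Given a
        non-trivial reduced word in the \(T_k\) and two distinct sheaves
        \(S_k,S_l\), at least one of the sheaves differs from the one in which
        the word twists first. The word gives that sheaf positive height. This
        proves the first and last assertions.

        Let \(E\) be spherical. Its self-extensions are one-dimensional in each
        degree, so they are trivial representations. By
        Theorem~\ref{thm:descent} we may assume \(E\) has height zero. Then
        \eqref{eqn:topweight} and Lemma~\ref{lem:top} give
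        \(p_*E\cong U\otimes S_k\). The coordinates \(u,v\) have non-zero
        weight, so they annihilate the cohomology sheaves of \(E\), which are
        therefore direct sums of copies of \(S_k\). If there were more than one
        non-zero cohomology sheaf, a non-zero map from the highest to the lowest
        would give a negative self-extension. Since \(\Hom(E,E)=\bbC\), we
        conclude that \(E\) is a shift of \(S_k\).

        Thus every spherical object is a shift of some \(gS_{k_0}\). Any power
        of \(T_{k_0}\) at the right end of \(g\) can be absorbed into the shift.
    \end{proof}
\end{corollary}

\section{From spheres to symmetries}

An autoequivalence need not be equivariant, so it is not immediate that
Theorem~\ref{thm:descent} applies to the images of several \(S_k\) at once. It
does, because the relevant extension groups are too small to carry large
weights. Set \(c=\max\big(r,\binom r2\big)\).

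\begin{lemma}\label{lem:small}
    A representation of \(\SL(V)\) of dimension at most \(c\) has weights in
    \(\{-1,0,1\}\). If it has dimension less than \(r\), then it is trivial. If
    it has dimension \(r\), then it is trivial, \(V\), or \(V^*\).

    \begin{proof}
        The last two claims are standard. For the first, it suffices to show
        that an irreducible representation other than some \(\bigwedge^jV\) has
        dimension greater than \(c\). If it is \(\Sym^aV\) or \(\Sym^aV^*\) with
        \(a\geq 2\), its dimension is at least \(\binom{r+1}2\). Otherwise
        \(r\geq 3\), the Weyl orbit of its highest weight has at least
        \(\binom r2=c\) elements, and it has a further weight outside this orbit
        because it is not minuscule.
    \end{proof}
\end{lemma}

\subsection{Straightening chains} Call a sequence \((C_k)_{k\in\bbZ}\) of
spherical objects of \(\Dm X\) a \emph{chain} if the following hold for all
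\(k\).
\begin{enumerate}[(c1)]
    \item The space \(\Ext^*(C_k,C_{k+1})\) lies in degrees \(0\) and \(1\),
        where it has dimensions \(\#\{i\mid d_i=1\}\) and \(r\) respectively.
    \item The space \(\Ext^*(C_k,C_{k+2})\) lies in degrees \(0,1,2\), and has
        dimension \(\binom r2\) in degree \(2\). For \(j=0,1\), the composition
        \(\Ext^j(C_k,C_{k+1})\otimes\Hom(C_{k+1},C_{k+2})\to\Ext^j(C_k,C_{k+2})\)
        has cokernel of dimension at most \(c\).
    \item For the standard flop, the composition in (c2) with \(j=0\) is
        isomorphic to the multiplication
        \(\bbC^r\otimes\bbC^r\to\Sym^2\bbC^r\).
\end{enumerate}
By \eqref{eqn:ext} the sequence \((S_k)\) is a chain, and hence so is its image
under any autoequivalence of \(\Dm X\). For the standard flop we write
\(S_k'=\OO_P(k)\in\Db W\), and \(F'\) for the group generated by the twists in
these sheaves. The results of \S\,\ref{sec:anatomy} then also hold on \(W\),
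using \(\SL(V')\) in place of \(\SL(V)\).

\begin{theorem}\label{thm:chains}
    For every chain \((C_k)\), there are integers \(a,b\) such that either
    \begin{enumerate}[\normalfont(i)]
        \item there is a \(g\in F\) with \(gC_k\cong S_{a+k}[b]\) for all \(k\),
            or
        \item \(W\) is the standard flop, and there is a \(g\in F'\) with
            \(g\Omega C_k\cong S'_{a+k}[b]\) for all \(k\).
    \end{enumerate}

    \begin{proof}
        We first arrange that \(\SL(V)\) acts trivially on every
        \(\Hom(C_k,C_{k+1})\). Unless \(W\) is the standard flop, this is
        automatic from (c1) and Lemma~\ref{lem:small}. For the standard flop, an
        element of \(G\) acts on two consecutive \(\Hom\)-spaces by matrices
        \(\gamma,\gamma'\) such that \(\gamma\otimes\gamma'\) preserves the
        kernel \(\bigwedge^2\bbC^r\) in (c3). This forces \(\gamma\) and
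        \(\gamma'\) to be proportional, and so equal, since \(G\) has no
        non-trivial characters. The spaces \(\Hom(C_k,C_{k+1})\) are thus all
        isomorphic as representations of \(G\). They have dimension \(r\), so by
        Schur's lemma one of the two factors of \(G\) acts trivially. If that
        factor is \(\SL(V')\), we apply the argument below to the chain
        \((\Omega C_k)\) on \(W\) and obtain (ii).

        Now (c1), (c2) and Lemma~\ref{lem:small} show that
        \(\Ext^*(C_k,C_{k+1})\) and \(\Ext^*(C_k,C_{k+2})\) have weights in
        \(\{-1,0,1\}\). By Serre duality so do all self-extensions of
        \(C_k\oplus C_{k+1}\oplus C_{k+2}\), and Theorem~\ref{thm:descent}
        gives a \(g_k\in F\) that sends this sum to height zero. Consecutive
        members of a chain are not shifts of each other, by (c1). Applying the
        last assertion of Corollary~\ref{cor:spheres} to \(g_{k+1}g_k^{-1}\)
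        shows that \(g=g_k\) is independent of \(k\). Thus
        \(gC_k\cong S_{a_k}[b_k]\) for all \(k\), with \(a_{k+1}\neq a_k\).

        The weight one part of \(\Ext^*(C_k,C_{k+1})\) lies in degree \(1\) and
        has dimension at most one. By \eqref{eqn:topweight} it is
        \(\Ext^*_Y(S_{a_k},S_{a_{k+1}}(-1))[b_{k+1}-b_k-1]\).
        Lemma~\ref{lem:delta} then leaves two possibilities:
        \[
            (a_{k+1},b_{k+1})=(a_k+1,\,b_k)\qquad\text{or}\qquad
            (a_{k+1},b_{k+1})=(a_k-1,\,b_k+D-2).
        \]
        If \(D=2\), then \(\Pic B=\bbZ/2\) and the two coincide. Suppose
        \(D>2\). Two consecutive steps of different kinds would give
        \(\Ext^{2-D}(C_k,C_{k+2})=\Hom(S_{a_k},S_{a_k})\neq 0\). Two consecutive
        steps of the second kind would give
        \(\Ext^2(C_k,C_{k+2})=\Ext^{2D-2}(S_{a_k},S_{a_k-2})=0\). Both
        contradict (c2), so every step is of the first kind.
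    \end{proof}
\end{theorem}

\subsection{Autoequivalences} An \(R\)-linear equivalence is determined by what
it does to the sheaves \(S_k\).

\begin{lemma}\label{lem:rigid}
    If \(\Psi\in\Aut_R(X)\) satisfies \(\Psi S_k\cong S_k\) for all \(k\), then
    \(\Psi\cong\mathrm{id}\). For the standard flop, no \(R\)-linear equivalence
    \(\Psi:\Db X\to\Db W\) satisfies \(\Psi S_k\cong S'_k\) for all \(k\).

    \begin{proof}
        In the first case, fix \(j\) and set \(Q=\Psi\OO(j)\). Then
        \(\RHom_B(\mathbf{L}i^*Q,\OO(k))=\HH^*(B,\OO(k-j))\), which is zero for
        \(j-r<k<j\) and is \(\bbC\) for \(k=j\). Hence
        \(\mathbf{L}i^*Q\cong\OO_B(j)\).

        For a closed point \(z\notin B\), the object \(\Psi^{-1}\OO_z\) is
        supported at \(z\) by \(R\)-linearity. It is a brick with no negative
        self-extensions, and so is a shift of \(\OO_z\)
        \cite[lemma 4.5]{Huy}. All derived fibres of \(Q\) are therefore
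        one-dimensional, and \(Q\) is a shifted line bundle. Since
        \(\Pic X=\Pic B\), we get \(Q\cong\OO(j)\).

        Thus \(\Psi\) fixes each summand of \(\mathscr{T}\). Being
        Fourier--Mukai, it is induced by an \(R\)-algebra automorphism of
        \(\Lambda\) that fixes the corresponding idempotents. Each
        \(\Hom(\OO(j),\OO(j'))\) is a torsion-free module of rank one over the
        normal domain \(R\), so the automorphism acts on it by a unit. These
        units are compatible with composition. The automorphism is therefore
        inner, and \(\Psi\cong\mathrm{id}\).

        In the second case, the same argument shows that \(\Psi\) sends
        \(\OO_X\) to \(\OO_W\), and the ample generator \(\OO_X(1)\) of
        \(\Pic X\) to the ample generator \(\OO_W(1)\) of \(\Pic W\). So
        \(\Gamma(\OO_X(1))\cong\Gamma(\OO_W(1))\) as \(R\)-modules. This is
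        false, as they are mutually inverse generators of the class group
        \(\mathrm{Cl}(R)\cong\bbZ\).
    \end{proof}
\end{lemma}

\begin{corollary}\label{cor:aut}
    We have
    \(\Aut_R(X)=\langle[1]\rangle\times\big(F\rtimes\langle L\rangle\big)
    \cong\bbZ\times(\bbZ\ast\Pic B)\).

    \begin{proof}
        Given \(\Phi\in\Aut_R(X)\), apply Theorem~\ref{thm:chains} to the chain
        \((\Phi S_k)\). Lemma~\ref{lem:rigid} excludes case (ii), and in case
        (i) it gives \(\Phi\cong g^{-1}L^a[b]\). If \(gL^a[b]\cong\mathrm{id}\),
        then \(g\) sends every \(S_k\) to height zero. So \(g=1\) by
        Corollary~\ref{cor:spheres}, and then \(L^a\) and \([b]\) are trivial.
        Finally \(\Pic B\) permutes the free generators of \(F\) simply
        transitively, so \(F\rtimes\Pic B\) is the free product of
        \(\langle T_0\rangle\) and \(\Pic B\).
    \end{proof}
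\end{corollary}

\begin{corollary}\label{cor:W}
    Theorems~\ref{key:spheres} and~\ref{key:aut} hold.

    \begin{proof}
        We transport Corollaries~\ref{cor:spheres} and~\ref{cor:aut} across
        \(\Omega\), which sends \(\OO_X(j)\) to \(\OO_W(-j)\) for
        \(0\leq j<r\). The objects \(S_0\) and \(\OO_P(-r)[r-1]\) both
        correspond to the simple \(\Lambda\)-module at the vertex \(j=0\), so
        \(\Omega T_0\Omega^{-1}=T_{\OO_P(-r)}\). The window shift formula
        \cite[\S 3]{HLS} reads
        \(\Omega\,T_0L\,\Omega^{-1}\cong(-)\otimes\OO_W(-1)\). (It can be
        checked on the summands of \(\mathscr{T}\), using the Koszul complex of
        \(x_1,\dots,x_r\).) Thus \(\Omega\) carries the group generated by
        \([1]\), \(T_0\) and \(L\) to the group generated by \([1]\),
        \(T_{\OO_P}\) and \((-)\otimes\OO_W(1)\).
    \end{proof}
\end{corollary}

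\subsection{Restricting to the Mukai flop} Now take the standard flop with
\(n\geq 2\). The function \(t=\sum x_iy_i\) makes \(X\) a smooth family over
\(\mathbb{A}^1\), with central fibre \(j:X_0\to X\) isomorphic to \(T^*\bbP^n\).
Define \(W_0\subset W\) in the same way, and set \(R_0=R/t\). The tilting
bundles restrict to tilting bundles with endomorphism algebra \(\Lambda/t\), so
\(\Omega\) induces an equivalence \(\Omega_0:\Db X_0\to\Db W_0\) compatible with
pushforward.

For \(A\in\Dm X_0\), let \(\theta_A\in\Ext^2(A,A)\) be the product of its Atiyah
class with the Kodaira--Spencer class of the family. We use the following
results of Huybrechts--Thomas \cite[propositions 3.1, 1.4, 2.7]{HT}. They are
stated there for projective families and apply equally to objects with proper
support (compare \cite{ADM}).
\begin{itemize}
    \item There is a long exact sequence, natural in \(A'\),
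        \begin{equation}\label{eqn:les}
            \cdots\to\Ext^{q-2}(A,A')\xrightarrow{\theta_A}\Ext^q(A,A')\to
            \Ext^q_X(j_*A,j_*A')\to\Ext^{q-1}(A,A')\to\cdots.
        \end{equation}
    \item If \(A\) is a \(\bbP^n\)-object and \(\theta_A\neq 0\), then \(j_*A\)
        is spherical, and \(j_*\) intertwines the \(\bbP\)-twist in \(A\) with
        \(T_{j_*A}\).
\end{itemize}
In particular \(j_*\) intertwines the \(\bbP\)-twist in \(\OO_B(k)\) with
\(T_k\). Each \(g\in F\) thus determines a product \(g_0\) of \(\bbP\)-twists
satisfying \(j_*g_0\cong gj_*\).

\begin{lemma}\label{lem:mukaichain}
    If \(A\in\Dm X_0\) is a \(\bbP^n\)-object, then \(j_*A\) is spherical. If
    \(\Phi\) is an autoequivalence of \(\Dm X_0\), then
    \(\big(j_*\Phi\OO_B(k)\big)_{k\in\bbZ}\) is a chain.

    \begin{proof}
        The Grothendieck group of \(\Dm X_0\) is generated by the sheaves
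        \(\OO_B(k)\), and
        \[
            \Ext^*_{X_0}(\OO_B(k),\OO_B(l))=\bigoplus_q
            \HH^*\big(B,\Omega_B^q(l-k)\big)[-q]
        \]
        has Euler characteristic \(n+1\) for all \(k,l\). So
        \(\chi(A,A)=(n+1)\mu(A)^2\), where \(\mu\) is the additive function with
        \(\mu(\OO_B(k))=1\). A \(\bbP^n\)-object therefore has \(\mu=\pm1\).

        Let \(\tau(A)\in\bbC\) be the Serre trace of \(\theta_A^n\). Up to a
        universal constant, this is the contraction of the \(n\)th power of the
        Kodaira--Spencer class with the Chern character
        \(\ch_n(A)\in\HH^n_B(X_0,\Omega^n_{X_0})\). The latter is \(\mu(A)\)
        times the class of \(B\), so \(\tau(A)=\mu(A)\,\tau(\OO_B)\). Since
        \(S_0\) is spherical, \eqref{eqn:les} shows that
        \(\theta_{\OO_B}^n\neq 0\), and hence \(\tau(\OO_B)\neq 0\). Thus
        \(\theta_A\neq 0\) for every \(\bbP^n\)-object, which proves the first
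        claim.

        Write \(A_k=\Phi\OO_B(k)\). By Bott's formula,
        \(\Ext^*(A_k,A_{k+1})\cong\bbC^r\) and
        \(\Ext^*(A_k,A_{k+2})\cong\Sym^2\bbC^r\oplus\bigwedge^2\bbC^r[-1]\),
        with the evident composition in degree zero. On these spaces \(\theta\)
        vanishes for degree reasons. So \eqref{eqn:les} gives (c1), (c3), and
        the dimensions in (c2), along with an exact sequence
        \[
            0\to{\textstyle\bigwedge^2}\bbC^r\to
            \Ext^1_X(j_*A_k,j_*A_{k+2})\to\Sym^2\bbC^r\to 0.
        \]
        By naturality, the products in (c2) surject onto the last term. Their
        cokernel thus has dimension at most \(\binom r2\).
    \end{proof}
\end{lemma}

\begin{corollary}\label{cor:mukai}
    Theorem~\ref{key:mukai} holds.

    \begin{proof}
        The functor \(j_*\) is exact and fully faithful on sheaves. So if
        \(j_*A\cong S_k[b]\), then \(A\cong\OO_B(k)[b]\). Given a
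        \(\bbP^n\)-object \(A\), Lemma~\ref{lem:mukaichain} and
        Corollary~\ref{cor:spheres} provide a \(g\in F\) with
        \(j_*g_0A\cong gj_*A\cong S_k[b]\). This proves transitivity.

        Given \(\Phi\in\Aut_{R_0}(X_0)\), Lemma~\ref{lem:mukaichain} and
        Theorem~\ref{thm:chains} likewise give either
        \(g_0\Phi\OO_B(k)\cong\OO_B(a+k)[b]\) for all \(k\), or the analogous
        statement for \(\Omega_0\Phi\) on \(W_0\). The proof of
        Lemma~\ref{lem:rigid} applies verbatim to \(X_0\), because
        \(n\geq 2\) ensures that \(\mathrm{Cl}(R_0)\cong\bbZ\). It excludes the
        second case, and shows in the first that \(\Phi\cong g_0^{-1}L^a[b]\).
        Finally, if \(g_0L^a[b]\cong\mathrm{id}\) then \(g\) sends every \(S_k\)
        to height zero, so \(g=1\). The group is thus
        \(\bbZ\times(F\rtimes\bbZ)\), as in Corollary~\ref{cor:aut}.
    \end{proof}
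\end{corollary}

\subsection{Compact examples} Theorem~\ref{thm:chains} makes no use of
\(R\)-linearity, and this allows us to apply it globally.

\begin{corollary}\label{cor:projective}
    Theorem~\ref{key:projective} holds.

    \begin{proof}
        The category \(\mathcal{D}\subset\Db\mathcal{V}\) of complexes supported
        on \(P\) depends only on the formal neighbourhood of \(P\) \cite{Orl}.
        We identify it with \(\Dm X\) for the standard flop (or with
        \(\Dm X_0\)), so that \(P\) corresponds to \(B\). By
        Corollary~\ref{cor:spheres}, the twists in the sheaves \(\OO_P(k)\)
        freely generate a group \(F\), no non-trivial element of which permutes
        the shifts of these sheaves. Standard autoequivalences do permute them,
        and hence normalise \(F\). This gives the subgroup
        \(F\rtimes\Aut^{\mathrm{st}}(\mathcal{V})\).

        Any autoequivalence \(\Phi\) is Fourier--Mukai \cite[theorem 5.14]{Huy}
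        and commutes with the Serre functor, so it preserves the objects fixed
        by \((-)\otimes\omega_{\mathcal{V}}\). By the hypothesis on
        \(\omega_{\mathcal{V}}\), the support of such an object has finite image
        under \(\pi\). If it is a brick with no negative self-extensions, it
        therefore either lies in \(\mathcal{D}\) or is a shifted skyscraper
        sheaf. The sheaves \(\OO_P(k)\) are rigid and generate \(\mathcal{D}\),
        so \(\Phi\) preserves \(\mathcal{D}\). It follows that \(\Phi\) sends
        skyscrapers at points outside \(P\) to shifted skyscrapers.

        Apply Theorem~\ref{thm:chains} to the images of the \(\OO_P(k)\), using
        Lemma~\ref{lem:mukaichain} for the Mukai flop. In case (i), after
        composing with an element of \(F\) and a shift, we have
        \(\Phi\OO_P(k)\cong\OO_P(a+k)\) for all \(k\). As in the proof of that
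        theorem, \(\Phi\) acts on all the spaces \(\Hom(\OO_P(k),\OO_P(k+1))\)
        by one linear map, up to scalars. So it sends the Koszul resolution of a
        point of \(P\) to the Koszul resolution of another point. Hence \(\Phi\)
        sends every skyscraper to a shifted skyscraper, and is standard
        \cite[corollaries 5.23, 6.14]{Huy}.

        It remains to show that if \(\Phi_1\) and \(\Phi_2\) both fall in case
        (ii), then \(\Phi_2^{-1}\Phi_1\) falls in case (i). Suppressing
        \(\Omega\) (or \(\Omega_0\)), write
        \(\Phi_eS_k\cong g_eS'_{a_e+k}[b_e]\) with \(g_e\in F'\), for \(e=1,2\).
        Conjugation by \(\Phi_2\) takes the twist in \(S_k\) to the twist in
        \(\Phi_2S_k\). So \(\Phi_2F\Phi_2^{-1}=g_2F'g_2^{-1}=F'\), as groups
        acting on the objects of \(\mathcal{D}\). In particular
        \(\Phi_2^{-1}g_1g_2^{-1}\Phi_2\) acts as some \(g\in F\), and
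        \(\Phi_2^{-1}\Phi_1S_k\cong gS_{a_1-a_2+k}[b_1-b_2]\) as required.
    \end{proof}
\end{corollary}

\end{document}
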